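# Universal tightness of the largest cluster and the critical long-range two-point function for random-cluster models with $1\le q\le 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Bernoulli percolation on any finite graph, the size of the largest cluster is of the order of its median, with tail bounds that do not depend on the graph. The known proof rests on the BK inequality, which fails for the random-cluster model.

We show that this universal tightness holds for the random-cluster model with cluster weight $q\ge1$ if and only if $q\le2$. In particular it holds for the FK-Ising model. Our upper tail is of Poisson type, which is optimal and improves the exponential bound known for $q=1$. As an application we prove that the critical two-point function of the long-range model on $\mathbb Z^d$, with couplings of order $|x|^{-d-\alpha}$, is of order $|x|^{-d+\alpha}$ for all $0<\alpha<1$ and $1\le q\le2$.

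## 1. Introduction

Consider a finite graph $(V,E)$, without loops but possibly with multiple edges, and the random-cluster measure

$$\phi(\omega)\propto q^{k(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e),\qquad \omega\subset E .$$

Here $q\ge1$, $p_e\in[0,1]$, and $k(\omega)$ is the number of clusters of $(V,\omega)$. Boundary conditions can be represented by edges with $p_e=1$. The case $q=1$ is Bernoulli percolation and $q=2$ is the FK-Ising model. We write $\phi[f]$ for expectations and $K_x$ for the vertex set of the cluster of $x$.

For $F\subset E$ let $\phi_F$ be the random-cluster measure on $(V,F)$. For $A\subset V$ let $F-A$ be the set of edges of $F$ with no endpoint in $A$. We use two standard facts, see [9], Chapter 3.

* **(F1)** The measure $\phi_F$ satisfies the FKG inequality, and it is stochastically increasing in $F$ and in the $p_e$.
* **(F2)** Given that all edges between $A$ and $V\setminus A$ are closed, and given the configuration inside $A$, the rest of a $\phi_F$-configuration has law $\phi_{F-A}$.

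Fix a non-empty set $\Lambda\subset V$ and call $w(A)=|A\cap\Lambda|$ the *weight* of $A$. Put

$$W_x=w(K_x),\qquad W=\max_xW_x,\qquad M=\min\{n\in\mathbb N:\ \phi(W\ge n)\le1/2\}.$$

Thus $M\ge2$ and $\phi(W\ge M-1)>1/2$.

For $q=1$, Hutchcroft's universal tightness theorem ([13], Theorem 2.2) states that $W/M$ has an exponential upper tail and a linear lower tail, with absolute constants. (He uses a slightly different quantile.) It implies a hyperscaling inequality, and it is a basic tool in the study of critical long-range percolation [13–16].

The situation is different for $q>1$. It is pointed out in [13] that the other arguments of that paper extend to the random-cluster model, whereas this theorem depends on the BK inequality in an essential way. That inequality is false for $q>1$. For the critical FK-Ising model, tail bounds for the largest cluster are known on $\mathbb Z^2$ [11], and moment bounds have been announced on $\mathbb Z^3$ [17]. Some other consequences of the BK inequality have been recovered at $q=2$ in [6, 17], and the analogous question for the Gaussian free field is studied in [22]. To our knowledge, tightness on arbitrary graphs was not known for any $q>1$.

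Our aim is to determine the values of $q\ge 1$ for which it holds.

**Theorem 1.** *Let $1\le q\le2$. For every finite graph, all edge parameters, every $\Lambda$, every $x\in V$, every integer $k\ge1$ and every $\varepsilon>0$,*

$$\phi(W\ge4kM)\le\frac{128^k}{k!},\tag{1}$$

$$\phi\big(W_x\ge4(k+1)M\big)\le32\,\frac{128^k}{k!}\,\phi(W_x\ge M),\tag{2}$$

$$\phi(W<\varepsilon M)\le4\varepsilon^{2/5}.\tag{3}$$

The order $e^{-ck\log k}$ in (1) cannot be improved. Indeed, on a star with $n$ leaves the edges are independent. If each is open with probability $1/n$ and $\Lambda=V$, then $W-1$ is asymptotically Poisson and $M=3$. On the other hand, (3) is weaker than the linear bound known for $q=1$, and we do not claim that the exponent $2/5$ is optimal.

The restriction on $q$ is necessary. This is a short consequence of the first-order transition found by Bollobás, Grimmett and Janson [4].

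**Theorem 2.** *Let $q>2$. There are $\varepsilon>0$ and a sequence $p_n$ such that, on the complete graph with $n$ vertices and with $\Lambda=V$, both $\phi(W<n^{2/3})$ and $\phi(W>\varepsilon n)$ tend to $1/2$.*

The difficulty in Theorem 1 is that revealing open edges wires their endpoints together, which makes further connections more likely. We avoid this with a randomized exploration that reveals a connection between two points and leaves an exactly *free* measure on the unexplored edges (Theorem 3). At $q=2$ it is a version of the backbone exploration of the Ising model [1], seen through random even subgraphs [10]. For $q<2$ it is combined with a colouring of clusters of the kind used in [4]. This is the content of Section 2.

In Section 3 we choose the target of the exploration in $\Lambda$ and study how the cluster is cut up. This gives a bounded size-bias inequality, in the sense of [2], for the total weight of the large clusters (Theorem 4). We then prove Theorems 1 and 2 and a hyperscaling inequality.

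Section 4 treats the long-range model with couplings of order $|x|^{-d-\alpha}$. Fisher, Ma and Nickel [7] and Sak [20] predicted that, for $\alpha$ below a crossover value, the critical two-point function of such models decays as $|x|^{-d+\alpha}$. For $q=1$, Hutchcroft proved the upper bound on average for $\alpha<d$ [14]. Building on Bäumler and Berger [3], he also proved pointwise bounds for $\alpha<1$ [15]. For $q=2$ the averaged upper bound is classical when the couplings are reflection positive [8]. Theorem 5 extends the results of [14, 15] just described to all $q\in[1,2]$. It needs no small parameter and applies below the upper critical dimension. The related question of continuity of the phase transition for $1<q<2$ is the subject of the recent preprint [23], which we do not use.

## 2. Exploration of a connection and a Simon–Lieb inequality

From now on $1\le q\le2$, except in the proof of Theorem 2. Fix an order on $E$. Independently of $\omega$ and of each other, attach to every edge a uniformly chosen endpoint and a mark. The mark is *keep* with probability $q/2$ and *erase* otherwise. We denote by $\mathbf P$ and $\mathbf E$ the joint law and expectation.

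Let $x,y\in V$. On the event $\{x\leftrightarrow y\}$ we define the *exploration from $x$ to $y$*. Its state is a pair $(F,v)$, where $F$ is the set of unexplored edges and the vertex $v$ is called the tip. The initial state is $(E,x)$.

As long as $F$ contains an edge at $v$, take the first such edge $e=\{v,v'\}$, reveal it and remove it from $F$. In the following rules, connections refer to $\omega\cap F$ after this removal.

1. If $e$ is closed, the tip stays at $v$.
2. If $e$ is open and $v\leftrightarrow v'$, the tip goes to the chosen endpoint of $e$.
3. If $e$ is open and $v\not\leftrightarrow v'$, the tip goes to the endpoint that is connected to $y$. The cluster $A$ of the other endpoint is called a *piece*. If $e$ is marked *keep*, nothing more is done. Otherwise the piece is *erased*: we reveal $A$ and all edges touching it, and replace $F$ by $F-A$.

The tip is always connected to $y$ in $\omega\cap F$. The exploration stops when $F$ has no edge at the tip, which is then $y$.

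The *record* $\mathcal H$ consists of the successive states, the values of the revealed edges and the erased pieces. It does not distinguish rule 2 from rule 3 with a kept piece. Let $F$ now denote the final set of unexplored edges, and put $\omega'=\omega\cap F$.

**Theorem 3.** *Conditionally on $\{x\leftrightarrow y\}$ and on $\mathcal H$, the configuration $\omega'$ has law $\phi_F$.*

**Proof.** We show by induction that, given the record up to a state $(F,v)$, the law of $\omega\cap F$ is $\phi_F(\cdot\mid v\leftrightarrow y)$. This holds initially. At the end $v=y$, so it gives the theorem.

Let $e=\{v,v'\}$ be the next edge, and put $F'=F\setminus\{e\}$ and $\xi=\omega\cap F'$. If $e$ is closed, the induction step is immediate. The probability that $e$ is open and that $\xi$ takes a given value is proportional to

$$\phi_{F'}(\xi)\;q^{-\mathbf 1\{v\not\leftrightarrow v'\}}\;\mathbf 1\{y\leftrightarrow\{v,v'\}\},\tag{4}$$

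with connections taken in $\xi$.

Let $z\in\{v,v'\}$, and consider the outcome "the new tip is $z$ and nothing is erased". It requires $z\leftrightarrow y$. In that case its probability is $1/2$ if $v\leftrightarrow v'$ and $q/2$ otherwise. Multiplying by (4), we get in both cases

$$\tfrac12\,\phi_{F'}(\xi)\,\mathbf 1\{z\leftrightarrow y\},$$

as required.

Next consider the outcome "the new tip is $z$, and the piece $A$, with given open edges, is erased". The corresponding weight is a constant times $\phi_{F'}(\xi)\mathbf 1\{z\leftrightarrow y\}$, restricted to the event that $A$ is a cluster with these open edges. Since $z\notin A$, (F2) shows that the remaining configuration has law $\phi_{F'-A}(\cdot\mid z\leftrightarrow y)$. □

**Remark 2.1.** Let $U$ consist of $x$ and the endpoints of all revealed open edges. This set is determined by $\mathcal H$ and is connected by the revealed open edges. Hence $K_x$ is the set of vertices joined to $U$ in $\omega'$. The clusters of $\omega'$ inside $K_x$ are the kept pieces and some singletons. The other clusters of $\omega'$ are those of $\omega$.

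The next lemma is needed only in Section 4. For $q\in\{1,2\}$ it is a form of the Simon–Lieb inequality [5, 18, 21]. We include a proof for $q\in[1,2]$, without any claim of priority. Write $\tau_F(x,y)=\phi_F(x\leftrightarrow y)$.

**Lemma 2.1.** *For $F\subset E$ and $x,y\in V$,*

$$\tau_E(x,y)\le\tau_F(x,y)+\sum_{(a,b)}\tau_F(x,a)\,p_{ab}\,\tau_E(b,y),$$

*where the sum is over both orientations of all edges of $E\setminus F$.*

**Proof.** We use induction on $|E|$. The claim is trivial if $x$ has no incident edge. Otherwise let $e=\{x,z\}\in E$, and put $p=p_e$ and $E'=E\setminus\{e\}$. We have the identity

$$q^{\mathbf 1\{x\leftrightarrow z\}}\mathbf 1\{y\leftrightarrow\{x,z\}\}=\mathbf 1\{z\leftrightarrow y\}+(q-1)\mathbf 1\{x\leftrightarrow y\}+(2-q)\mathbf 1\{x\leftrightarrow y,\ x\not\leftrightarrow z\}.$$

Summing over the state of $e$ therefore gives

$$\begin{aligned}\zeta_E\,\tau_E(x,y)={}&(1-p)\tau_{E'}(x,y)\\&+\frac pq\Big[\tau_{E'}(z,y)+(q-1)\tau_{E'}(x,y)+(2-q)\phi_{E'}(x\leftrightarrow y,\ x\not\leftrightarrow z)\Big],\end{aligned}\tag{5}$$

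where $\zeta_E=1-p+\frac pq\big(1+(q-1)\tau_{E'}(x,z)\big)$.

Suppose that $e\notin F$. Since $\zeta_E\ge1-p+p/q\ge1/q$, (5) yields $\tau_E(x,y)\le\tau_{E'}(x,y)+p\,\tau_{E'}(z,y)$. The induction hypothesis and (F1) finish this case.

Suppose that $e\in F$, and put $F'=F\setminus\{e\}$. Define $h(a)=\mathbf 1\{a=y\}+\sum_bp_{ab}\tau_E(b,y)$, where the sum is over the edges of $E\setminus F$ at $a$. We must show that $\tau_E(x,y)\le\sum_a\tau_F(x,a)h(a)$. By induction and (F1),

$$\tau_{E''}(v,y)\le\sum_a\tau_{F\cap E''}(v,a)h(a)\qquad\text{for all }E''\subset E',\ v\in V.\tag{6}$$

The function $\psi(A)=\mathbf 1\{x\notin A\}\sum_a\tau_{F'-A}(x,a)h(a)$ is decreasing in $A$. Conditioning on $K_z$, and using (F2), (6) and (F1), we obtain

$$\phi_{E'}(x\leftrightarrow y,\ x\not\leftrightarrow z)\le\phi_{E'}[\psi(K_z)]\le\phi_{F'}[\psi(K_z)]=\sum_a\phi_{F'}(x\leftrightarrow a,\ x\not\leftrightarrow z)h(a).$$

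Insert this bound and (6) into (5), whose coefficients are non-negative. By (5) applied to $F$, the result is $\zeta_E\tau_E(x,y)\le\zeta_F\sum_a\tau_F(x,a)h(a)$. Finally, $\zeta_F\le\zeta_E$ by (F1). □

## 3. Size-bias inequality and tightness of the largest cluster

Fix an integer $m\ge2$. Call a set *large* if its weight is at least $m$, and *small* otherwise. Singletons are small. Let $X$ be the total weight of the large clusters, which is an increasing function of $\omega$. Put

$$u=\phi(X=0)=\phi(W<m).$$

**Theorem 4.** *Suppose that $u>0$. For every $x\in V$ and every non-decreasing $f:\mathbb R\to[0,\infty)$,*

$$\phi\big[W_x\mathbf 1\{W_x\ge m\}\big]\le4m\,u^{-2}\,\phi(W_x\ge m),\tag{7}$$

$$\phi\big[f(X-4m)\mathbf 1\{W_x\ge m\}\big]\le8u^{-2}\,\phi[f(X)]\,\phi(W_x\ge m).\tag{8}$$

The proof uses two lemmas. The first is deterministic and describes how a large cluster is cut into pieces as the target varies. The second replaces the BK inequality.

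Fix $\omega$, $x$ and the chosen endpoints. Erasing a piece removes no open edge from the cluster of the tip, so the marks do not affect the sequence of open edges examined at the tip. The target matters only through the choice of a side in rule 3.

Following both sides at every application of rule 3, we obtain a binary tree of subsets of $K_x$. Its root is $K_x$, each internal node is the disjoint union of its two children, and its leaves are the singletons. The pieces of the exploration from $x$ to $y$ are the siblings of the nodes on the branch leading to $\{y\}$. They are kept independently with probability $q/2$.

For $y\in K_x$, let $\ell(y)$ be the number of large pieces. Let $s(y)$ be $W_x$ minus the total weight of the large pieces.

**Lemma 3.1.** *If $K_x$ is large, then*

$$w\{y\in K_x:\ell(y)=0\}\le2m,\qquad w\{y\in K_x:\ell(y)=1,\ s(y)<m\}\le m,\tag{9}$$

$$\sum_{y\in K_x\cap\Lambda}2^{-\ell(y)}\,\mathbf 1\{m\le s(y)\le4m\}\ge\frac m2.\tag{10}$$

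**Proof.** Starting from the root, move to the large child as long as there is exactly one. Let $A$ be the node at which this stops, and let $A_1,A_2,\dots$ be the small siblings met on the way.

A point of $A_i$ has $\ell=1$ and $s=w(A_1)+\dots+w(A_i)$. So the points outside $A$ with $s<m$ have total weight less than $m$. If $A$ has no large child, then $w(A)<2m$ and $\ell=0$ on $A$. If $A$ has two large children, then $\ell\ge1$ on $A$. In that case, if $y\in A$ has $\ell(y)=1$, then $s(y)$ is at least the weight of the child containing $y$, so $s(y)\ge m$. This proves (9).

For (10), descend from the root by choosing uniformly among the large children, until a node with no large child is reached. Let $A_1,\dots,A_{k-1}$ be the small siblings met on the way and let $A_k$ be the final node, so that $m\le w(A_k)<2m$. On $A_i$ we have $s=s_i:=w(A_1)+\dots+w(A_i)$.

Let $i$ be the first index with $s_i\ge m$. Let $j\ge i$ be the first index with $w(A_i)+\dots+w(A_j)\ge m$. Both exist because $A_k$ is large, and $s_j<m+m+2m$. Thus $A_1\cup\dots\cup A_k$ always contains at least $m$ points of $\Lambda$ with $m\le s\le4m$.

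A given point $y$ belongs to $A_1\cup\dots\cup A_k$ only if the descent visits the smallest large node containing $y$. Every large piece of $y$, except possibly the last, comes from an earlier node with two large children. So this event has probability at most $2^{1-\ell(y)}$. Taking expectations over the descent gives (10). □

Fix also an order on $V$. In the configuration $\omega'$ left by the exploration from $x$ to $y$, let $Z$ be the union of the large clusters. Let $B$ be the cluster of the first vertex of $Z$, with $B=\emptyset$ if $Z=\emptyset$. The symbols $K_x$, $W_x$ and $X$ continue to refer to $\omega$.

**Lemma 3.2.** *On $\{x\leftrightarrow y\}$, for every non-decreasing $f\ge0$,*

$$\mathbf P\big(B\neq\emptyset,\ w(K_x\setminus B)\ge m\mid\mathcal H\big)\le(1-u)\,\mathbf P(W_x\ge m\mid\mathcal H),\tag{11}$$

$$\mathbf E\big[f(w(Z))\,\mathbf 1\{w(K_x\setminus Z)\ge m\}\mid\mathcal H\big]\le\phi[f(X)]\,\mathbf P(W_x\ge m\mid\mathcal H).\tag{12}$$

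**Proof.** Given $\mathcal H$, the sets $F$ and $U$ are fixed, and $\omega'$ has law $\phi_F$ by Theorem 3. Let $\mathcal A$ be the increasing event that the set of vertices joined to $U$ is large. By Remark 2.1, $\mathbf P(W_x\ge m\mid\mathcal H)=\phi_F(\mathcal A)$.

Condition further on $Z=A$. By (F2), the configuration on $F-A$ has law $\phi_{F-A}$ conditioned on having no large cluster. This is a decreasing event, so by (F1) the conditional law is dominated by $\phi_F$. If $w(K_x\setminus A)\ge m$, then the configuration on $F-A$ belongs to $\mathcal A$. Hence

$$\mathbf P\big(w(K_x\setminus Z)\ge m\mid\mathcal H,Z\big)\le\phi_F(\mathcal A).$$

Since $\mathbf E[f(w(Z))\mid\mathcal H]=\phi_F[f(X)]\le\phi[f(X)]$, this proves (12).

The same argument applies when we condition on $B=A\neq\emptyset$. The decreasing event is now that no vertex preceding all those of $A$ lies in a large cluster. Since $\mathbf P(B\ne\emptyset\mid\mathcal H)=\phi_F(X>0)\le1-u$, we obtain (11). □

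**Proof of Theorem 4.** Put $\pi=\phi(W_x\ge m)$. For an event $\mathcal E$ concerning $\omega$ and the exploration, define

$$\mathbf Q(\mathcal E)=\sum_{y\in\Lambda}\mathbf P\big(x\leftrightarrow y,\ W_x\ge m,\ \mathcal E\text{ holds for the exploration from $x$ to $y$}\big).$$

The total mass $|\mathbf Q|$ of this measure is the left-hand side of (7). By (11), every event $\mathcal R$ determined by the record satisfies

$$u\,\mathbf Q(\mathcal R)\le\mathbf Q(\mathcal R,\ B=\emptyset)+\mathbf Q\big(w(K_x\setminus B)<m\big).$$

If $W_x\ge m$ and $w(K_x\setminus B)<m$, then $B$ is a piece, $\ell(y)=1$ and $s(y)<m$. So (9) gives

$$u\,\mathbf Q(\mathcal R)\le\mathbf Q(\mathcal R,\ B=\emptyset)+m\pi.\tag{13}$$

Let $\mathcal K$ be the event that no large piece is erased. It is determined by the record. On $\mathcal K\cap\{B=\emptyset\}$ we have $\ell(y)=0$. Hence (13) and (9) give $u\,\mathbf Q(\mathcal K)\le3m\pi$.

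The event $B=\emptyset$ requires every large piece to be erased. Since $(1-q/2)^\ell\le(q/2)^\ell$, we have $\mathbf Q(B=\emptyset)\le\mathbf Q(\mathcal K)$. Applying (13) to the sure event, we find

$$u\,|\mathbf Q|\le3m\pi/u+m\pi\le4m\pi/u,$$

which is (7).

On $\mathcal K\cap\{W_x\ge m\}$ we have $w(K_x\setminus Z)=s(y)$ and $w(Z)=X-s(y)$. Given $\omega$ and the chosen endpoints, $\mathcal K$ has probability $(q/2)^{\ell(y)}\ge2^{-\ell(y)}$. Integrate (12) over $\{x\leftrightarrow y\}$ and sum over $y\in\Lambda$. On the left, retain only the event $\mathcal K\cap\{m\le s(y)\le4m\}$. By (10),

$$\frac m2\,\phi\big[f(X-4m)\mathbf 1\{W_x\ge m\}\big]\le\phi[f(X)]\,|\mathbf Q|.$$

Together with (7), this is (8). □

**Proof of Theorem 1.** Let $N$ be the number of large clusters and let $S$ be the sum of their squared weights. Reveal whole clusters one at a time. By (F2) and (F1), each time a large cluster is found, the conditional probability of finding another is at most $1-u$. Thus $\phi[N]\le(1-u)/u$.

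Summing (7) over $x\in\Lambda$ gives $\phi[S]\le4mu^{-2}\phi[X]$. The Cauchy–Schwarz inequality gives $\phi[X]^2\le\phi[S]\phi[N]$. Therefore

$$\phi[X]\le4mu^{-2}\,\frac{1-u}u,\qquad\phi[S]\le16m^2u^{-5}.\tag{14}$$

Take $m=M$, so that $u\ge1/2$ and $\phi[X]\le16M$. Summing (8) over $x\in\Lambda$, we get

$$\phi[Xf(X-4M)]\le512M\,\phi[f(X)].$$

With $f=\mathbf 1_{[4(k-1)M,\infty)}$ this yields

$$\phi(X\ge4kM)\le\frac{128}k\,\phi\big(X\ge4(k-1)M\big).$$

So $\phi(X\ge4kM)\le128^k/k!$, which implies (1). Applying (8) with $f=\mathbf 1_{[4kM,\infty)}$ now gives (2).

In (3) we may suppose that $1/M<\varepsilon\le1/4$. Take $m=\lceil\varepsilon M\rceil$, so that $2\le m\le2\varepsilon M\le M-1$ and $u=\phi(W<\varepsilon M)$. Then

$$\phi[S]\ge(M-1)^2\,\phi(W\ge M-1)\ge M^2/8.$$

If $u>0$, (14) gives $u^5\le512\,\varepsilon^2$, and (3) follows. □

**Corollary 3.1.** *There is an absolute constant $C_1$ such that, for all $x\in V$,*

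$$\phi[W_x]\le16\,\phi[W_x\wedge M],\qquad\phi[W_x^3]\le C_1M^2\,\phi[W_x].$$

**Proof.** The first bound follows from (7) with $m=M$. For the second, use $W_x^3\le64M^2W_x$ on $\{W_x<8M\}$. On the complement, use (2) and $M\phi(W_x\ge M)\le\phi[W_x]$. □

**Remark 3.1.** Theorem 1 and its corollaries also hold for the free measure on a countable graph, with $\Lambda$ finite. Along an exhaustion by finite subgraphs, the probabilities of $\{W\ge n\}$ and $\{W_x\ge n\}$ increase to their infinite-volume values. In particular $M$ is eventually equal to its infinite-volume value.

As in [13], we obtain a hyperscaling inequality.

**Corollary 3.2.** *Let $\delta>1$, and suppose that $\phi(|K_x|\ge n)\le An^{-1/\delta}$ for all $x\in\Lambda$ and $n\ge1$. Then, for all $x\in\Lambda$,*

$$\sum_{y\in\Lambda}\phi(x\leftrightarrow y)\le C(A,\delta)\,|\Lambda|^{(\delta-1)/(\delta+1)}.$$

**Proof.** We have $(M-1)/2\le\sum_{x\in\Lambda}\phi(W_x\ge M-1)\le A|\Lambda|(M-1)^{-1/\delta}$. Hence $M\le C|\Lambda|^{\delta/(\delta+1)}$. By Corollary 3.1, $\phi[W_x]\le16\phi[W_x\wedge M]\le CM^{1-1/\delta}$. □

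On $\mathbb Z^d$ this reads $2-\eta\le d(\delta-1)/(\delta+1)$, whenever the two-point exponent $\eta$ and the cluster-volume exponent $\delta>1$ exist.

**Proof of Theorem 2.** We use two results of [4].

* For $q>2$ and $p=\lambda/n$ with $\lambda>\lambda_c=2\frac{q-1}{q-2}\log(q-1)$, there is $\varepsilon>0$ such that $\phi(W>\varepsilon n)\to1$.
* Colour each cluster red independently with probability $1/q$. Given the set $R$ of red vertices, the red subgraph is an Erdős–Rényi graph on $R$ with parameter $p$.

Since $\lambda_c<q$, we can fix $\lambda\in(\lambda_c,q)$ and $\rho\in(1/q,1/\lambda)$. Decrease $\varepsilon$ so that $\varepsilon+1/q<\rho$. By continuity in $p$, for large $n$ there is $p_n\le\lambda/n$ with $\phi(W>\varepsilon n)=1/2$.

Take a configuration with $n^{2/3}\le W\le\varepsilon n$. A given largest cluster is red with probability $1/q$. Conditionally on this, $|R|$ has mean at most $(\varepsilon+1/q)n$. So by Markov's inequality, $|R|\le\rho n$ with probability bounded away from zero.

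On the other hand, given $R$ with $|R|\le\rho n$, the red graph has mean degree at most $\rho\lambda<1$. The expected sum of its squared cluster sizes is then $O(n)$, so it has a cluster of size at least $n^{2/3}$ with probability $O(n^{-1/3})$. Hence $\phi(n^{2/3}\le W\le\varepsilon n)\to0$. □

## 4. Application to the critical long-range model

Let $d\ge1$ and $0<\alpha<d$. Write $|x|$ for the supremum norm, and put $\Lambda_r=\{x\in\mathbb Z^d:|x|\le r\}$. Let $J$ be a symmetric, summable function on $\mathbb Z^d\setminus\{0\}$ such that

$$J(x)\ge c_0|x|^{-d-\alpha}\quad\text{for some }c_0>0.$$

Given symmetric couplings $I(x,y)\ge0$, let $\phi^I$ be the free measure on $\mathbb Z^d$ with $p_{xy}=1-e^{-I(x,y)}$, and let $\tau^I$ be its two-point function. Let $\beta_c$ be the threshold for the existence of an infinite cluster when $I(x,y)=\beta J(x-y)$. Comparison with Bernoulli percolation gives $0<\beta_c<\infty$; for $d=1$ see [19].

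We use the sharpness theorem of [12], Theorem 1.5. For $q\ge1$, summable translation-invariant couplings and $\beta<\beta_c$, it states that $|K_0|$ has an exponential tail. In particular its mean $\chi(\beta)$ is finite.

Let $\tau$ be the two-point function at $\beta_c$. Below, $r\ge1$ is an integer, and $c,C$ are positive constants depending only on $d,\alpha,J,q$.

**Theorem 5.** *Let $1\le q\le2$. Then*

$$\sum_{y\in\Lambda_r}\tau(0,y)\le Cr^\alpha.\tag{15}$$

*If moreover $\alpha<1$ and $J(x)\le C|x|^{-d-\alpha}$, then for all $y\neq0$*

$$c|y|^{-d+\alpha}\le\tau(0,y)\le C|y|^{-d+\alpha}.\tag{16}$$

The proof follows the scheme of [14, 15]. We weaken the couplings, bound the largest cluster in a box, deduce a bound on the two-point function, and then restore the couplings. A smooth perturbation centred at the origin takes the place of the hierarchical decomposition of [14].

We need two comparisons. An edge with coupling $I+I'$ is equivalent to two parallel edges with couplings $I$ and $I'$. So Lemma 2.1, applied in finite volume and passed to the limit, gives

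$$\tau^{I+I'}(x,y)\le\tau^I(x,y)+\sum_{a\ne b}\tau^I(x,a)\,I'(a,b)\,\tau^{I+I'}(b,y).\tag{17}$$

Next, each added edge has conditional odds of being open at least $(e^{I'}-1)/q\ge e^{I'/2}-1$. Given the added edges, the original ones dominate $\phi^I$. Thus $\phi^{I+I'}$ dominates the union of a $\phi^I$-configuration and an independent percolation with parameters $1-e^{-I'/2}$. We call this *sprinkling*.

For $\beta\in[\beta_c/2,\beta_c]$, let $\mu_r$ be the free measure with couplings $\beta J(x-y)-D_r(x,y)\ge0$, where

$$D_r(x,y)=\tfrac12c_0\beta_c\,(r+|x|+|y|)^{-d-\alpha}.$$

Let $\tau_r$ be its two-point function, and let $M_r$ be the value of $M$ for $\mu_r$ and $\Lambda=\Lambda_r$. Comparing couplings gives the following.

* **(P1)** The measures $\mu_r$ increase with $r$, and $\tau_r$ increases to $\tau^{\beta J}$.
* **(P2)** The translate of $\mu_r$ by $z$ is dominated by $\mu_{r+2|z|}$.
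* **(P3)** On $\Lambda_r\times\Lambda_r$ we have $D_r-D_{2r}\ge2t_r$, where $t_r=c_1r^{-d-\alpha}$ and $c_1>0$ is a constant.

**Lemma 4.1.** *For all $\beta\in[\beta_c/2,\beta_c]$ we have $M_r^2\le Cr^{d+\alpha}$.*

**Proof.** As $\beta\uparrow\beta_c$, the probabilities $\mu_r(W\ge n)$ increase to their values at $\beta_c$. So it suffices to treat $\beta<\beta_c$.

Fix $k$ with $128^k/k!<1/4$. Since $\alpha<d$, we can fix an integer $L$ with $(L^d/(32k))^2\ge(12L)^{d+\alpha}$. Then fix $A$ with $L^{2d}\exp(-c_1A(6L)^{-d-\alpha})\le1/4$. Put $n_r=M_r-1$, and suppose that for some $r$

$$n_r^2\ge Ar^{d+\alpha}.\tag{18}$$

Let $R=6Lr$. The $L^d$ boxes $z+\Lambda_r$ with $z\in3r\{0,\dots,L-1\}^d$ are disjoint and lie in $\Lambda_R$. Call such a box good if $n_r$ of its points belong to one cluster. By (P1) and (P2), each box is good with $\mu_R$-probability at least $1/2$. So with probability at least $1/3$, at least a quarter of the boxes are good.

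Choose $n_r$ connected points in each good box, and sprinkle from $\mu_R$ to $\mu_{2R}$. By (P3), two chosen sets fail to be joined with probability at most $e^{-t_Rn_r^2}$. By the choice of $A$, all of them are joined with probability at least $3/4$. Hence, with $\Lambda=\Lambda_{2R}$,

$$\mu_{2R}\big(W\ge n_rL^d/4\big)\ge1/4.$$

By (1), this forces $n_rL^d/4\le4kM_{2R}\le8kn_{2R}$. By the choice of $L$, (18) then holds with $2R=12Lr$ in place of $r$.

Thus (18) holds for arbitrarily large $r$. This contradicts

$$n_r^2/2\le\sum_{x,y\in\Lambda_r}\tau_r(x,y)\le\chi(\beta)|\Lambda_r|.$$

So (18) fails for every $r$. □

From now on $\beta=\beta_c$.

**Lemma 4.2.** *For all $x\in\Lambda_r$ we have $\sum_{y\in\Lambda_r}\tau_r(x,y)\le Cr^\alpha$.*

**Proof.** Take $\Lambda=\Lambda_r$. For $t\in[0,t_r]$, let $\nu_t$ be obtained from $\mu_r$ by adding $2t$ to the coupling of every pair in $\Lambda_r$. By (P3), $\nu_t$ is dominated by $\mu_{2r}$, so its value of $M$ is at most $M_{2r}$.

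Put $Y=\sum_Kw(K)^2$, where the sum is over clusters, and let $g(t)=\nu_t[Y]$. The function $g$ is non-decreasing. Two distinct clusters $K,K'$ can be joined by $w(K)w(K')$ pairs in $\Lambda_r$, and joining them increases $Y$ by $2w(K)w(K')$. By sprinkling and Corollary 3.1, the lower right derivative of $g$ is at least

$$\nu_t\Big[Y^2-\sum_Kw(K)^4\Big]\ge g(t)^2-\sum_{x\in\Lambda_r}\nu_t[W_x^3]\ge g(t)^2-C_1M_{2r}^2\,g(t).$$

If $g(0)\ge2C_1M_{2r}^2$, this is at least $g(t)^2/2$ for all $t$. Integrating the derivative of the monotone function $-1/g$ then gives $1/g(0)\ge t_r/2$. In either case, by Lemma 4.1,

$$\sum_{x,y\in\Lambda_r}\tau_r(x,y)=g(0)\le\max\{2C_1M_{2r}^2,\ 2/t_r\}\le Cr^{d+\alpha}.\tag{19}$$

For $x,y,z\in\Lambda_r$, (P1) and (P2) give $\tau_r(x,y)\le\tau_{3r}(x+z,y+z)$. Sum over $y$, average over $z$, and apply (19) at scale $3r$. □

**Lemma 4.3.** *For all $x,y\in\Lambda_r$ we have $\tau(x,y)\le\tau_r(x,y)+Cr^{\alpha-d}$.*

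**Proof.** We have

$$D_r(a,b)\le C\sum_{j\ge1}(2^jr)^{-d-\alpha}\,\mathbf 1\{a,b\in\Lambda_{2^jr}\}.$$

For $j\ge1$, both $\tau_r$ and $\tau_{2r}$ are at most $\tau_{2^jr}$. So (17) and Lemma 4.2 give

$$\tau_{2r}(x,y)-\tau_r(x,y)\le C\sum_{j\ge1}(2^jr)^{-d-\alpha}(2^jr)^{2\alpha}\le Cr^{\alpha-d}.$$

Sum this bound over the scales $r,2r,4r,\dots$ and use (P1). □

**Proof of Theorem 5.** The bound (15) follows from Lemmas 4.2 and 4.3 with $x=0$.

Assume now that $\alpha<1$ and $J(x)\le C|x|^{-d-\alpha}$. Apply (17) with $I'$ equal to the couplings between $\Lambda_k$ and its complement. For $y\notin\Lambda_k$ this gives

$$\tau(0,y)\le\sum_{a\in\Lambda_k,\ b\notin\Lambda_k}\tau^{(k)}(0,a)\,\beta_cJ(b-a)\,\tau(b,y),\tag{20}$$

where $\tau^{(k)}\le\tau$ is the free two-point function in $\Lambda_k$.

As in [3, 15], we average over $k\in\{r+1,\dots,2r\}$. A pair $(a,b)$ occurs for at most $r\wedge|b-a|$ values of $k$, so the relevant kernel is $J_r(z)=\beta_cJ(z)\,(1\wedge|z|/r)$. Since $\alpha<1$, for $0<\varepsilon\le1$ we have

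$$\sum_{|z|\le\varepsilon r}J_r(z)\le C\varepsilon^{1-\alpha}r^{-\alpha},\qquad\sum_zJ_r(z)\le Cr^{-\alpha}.\tag{21}$$

*Upper bound in (16).* For $n\ge1$ put $H_n=\sup_z\tau(0,z)(|z|\wedge n)^{d-\alpha}$, which is finite. Let $|y|\ge4$ and $r=\lfloor|y|/4\rfloor$. Averaging (20) gives

$$\tau(0,y)\le\sum_{a\in\Lambda_{2r}}\tau(0,a)\sum_{b\neq a}J_r(b-a)\,\tau(b,y).$$

If $|b-a|\le\varepsilon r$, then $|b-y|\ge|y|/4$. By (15) and (21), these terms contribute at most $C\varepsilon^{1-\alpha}H_n(|y|\wedge n)^{\alpha-d}$.

If $|b-a|>\varepsilon r$, then $J_r(b-a)\le C_\varepsilon(r+|b-y|)^{-d-\alpha}$. Splitting the sum over $b$ into dyadic shells around $y$ and using (15), we see that these terms contribute at most $C_\varepsilon r^{\alpha-d}$.

For a small fixed $\varepsilon$ we obtain $H_n\le H_n/2+C$, uniformly in $n$. Letting $n\to\infty$ proves the upper bound.

*Lower bound in (16).* We first recall the argument of [5] showing that

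$$\gamma_k:=\sum_{a\in\Lambda_k,\ b\notin\Lambda_k}\tau^{(k)}(0,a)\,\beta_cJ(b-a)\ge1.$$

If not, then by continuity the corresponding quantity $\gamma$ is less than $1$ at some $\beta>\beta_c$. Let $\chi_\Delta$ be the largest expected size of the cluster of a vertex for the free measure on a finite set $\Delta$ at this $\beta$. Lemma 2.1, applied around each vertex as in (20), gives $\chi_\Delta\le|\Lambda_k|+\gamma\chi_\Delta$. Hence $\chi(\beta)<\infty$, which is impossible for $\beta>\beta_c$.

Averaging the inequality $\gamma_k\ge1$ over $k$ and using (21), we get

$$\sum_{a\in\Lambda_{2r}}\tau(0,a)\ge cr^\alpha.\tag{22}$$

Let $y\ne0$. Put $r=|y|$ and $R=Ar$, where $A\ge3$ is an integer, and take $\Lambda=\Lambda_R$. For $x\in\{0,y\}$, (22), translation invariance and Lemma 4.3 give

$$\mu_R[W_x]\ge cr^\alpha-Cr^dR^{\alpha-d}.$$

Fix $A$ so large that the right-hand side is at least $cr^\alpha/2$.

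Now sprinkle from $\mu_R$ to $\mu_{2R}$. Given the $\mu_R$-configuration, $0$ and $y$ end up connected with probability at least $1-e^{-t_RW_0W_y}$. By Lemma 4.1, $t_RM_R^2\le C$, so

$$\tau(0,y)\ge c\,t_R\,\mu_R\big[(W_0\wedge M_R)(W_y\wedge M_R)\big].$$

By the FKG inequality and Corollary 3.1, we conclude that

$$\tau(0,y)\ge c\,t_R\,\mu_R[W_0]\,\mu_R[W_y]\ge cr^{-d-\alpha}r^{2\alpha}=c|y|^{-d+\alpha}.\qquad\square$$
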